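\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\rot}{rot}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}

\begin{document}
\title{Horizontal foliations and maximal twisting numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to $C^1$ deformation, the $C^1$ foliations transverse to the fibres of a Seifert fibred rational homology sphere over $S^2$. With the orientation for which the star-shaped graph is indefinite, the deformation classes correspond bijectively to the negative maximal twisting numbers; in particular, their number is determined by the full path algorithm in Heegaard Floer homology. The main step holds over every orientable base when the Euler number is non-zero: horizontal foliations and horizontal contact structures have the same deformation classes. As applications, we determine the components with non-zero Euler number of the spaces of $C^1$ actions on the circle of polygon groups and of closed surface groups.
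\end{abstract}

\maketitle

\section{Introduction}
In \cite{EHN} Eisenbud, Hirsch and Neumann studied which Seifert fibred spaces carry a \emph{horizontal} foliation, that is, one transverse to the fibres. The hardest case, where the base is a sphere, was completed by Jankins and Neumann \cite{JN} and Naimi \cite{Naimi}. The answer was later expressed in terms of contact structures \cite{LM} and of Heegaard Floer homology \cite{LS}.

The next problem is to classify these foliations up to deformation. Equivalently, one asks for the components of the space of actions of the orbifold group of the base on the circle. Goldman \cite{Goldman} solved this for surface groups acting through a finite cover of $\mathrm{PSL}(2,\R)$. For diffeomorphisms, Bowden \cite{Bowden} and Vogel \cite{Vogel} used contact structures to show that the space can be disconnected, for example on $\Sigma(2,3,6k-1)$, and Mann \cite{Mann} separated components even in class $C^0$. These results are lower bounds. We know of no upper bound for diffeomorphisms over a hyperbolic base. Mann asks in \cite[Question 2.14]{Survey} whether the space of $C^r$ actions of a surface group has finitely many components; already for $\Z^2$, path connectedness in class $C^1$ is a theorem of Navas \cite{Navas}.

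In this paper we solve the problem in class $C^1$ for all Seifert fibred rational homology spheres over $S^2$, and for all circle bundles with non-zero Euler number over closed surfaces of genus at least two.

\subsection*{Foliations and contact structures}
Let $M$ be a closed oriented Seifert fibred space over an oriented base $B$. We write $\Fol(M)$ for the space of integrable horizontal plane fields of class $C^1$, with the $C^1$ topology, and $\Cont(M)$ for the space of smooth horizontal positive contact structures. Reversing the orientation of $M$ changes the sign of the Euler number $e(M)$ and does not affect $\Fol(M)$. Our sign convention is that $e(M)>0$ when the horizontal contact structures invariant under the circle action are negative.

\begin{teo}\label{teo:main}
If $e(M)>0$, then the path components of $\Fol(M)$ are open, and perturbing a foliation into a positive contact structure defines a bijection $c:\pi_0\Fol(M)\to\pi_0\Cont(M)$.
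\end{teo}

To invert $c$ we pair a positive structure with an invariant negative one. The flow along their intersection preserves a plane field lying between them. This construction goes back to Mitsumatsu \cite{Mitsumatsu} and Eliashberg and Thurston \cite{ET}. It was developed by Colin and Firmo \cite{CF} and by Massoni \cite{Massoni}, who obtains $C^0$ foliations from it; see also \cite{MZ}. In general the plane field is only continuous. Here the invariant structure forces the flow to expand area along the plane field, and after a modification near the zeros of the flow this gives $C^1$ regularity. The link between expansion and regularity appears for non-singular flows in work of Hozoori \cite{Hozoori}. We then show that every element of $\Fol(M)$ is the endpoint of a path of foliations built in this way.

\subsection*{The classification over the sphere}
Let $M=M(e_0;r_1,\dots,r_n)$ with $n\geq3$ and $r_i\in(0,1)$ rational, so that $e(M)=e_0+r_1+\dots+r_n$. Its standard graph is indefinite exactly when $e(M)>0$. A reduced fraction $\frac pq>r$ is a \emph{best upper approximation} for $r$ if no fraction with denominator at most $q$ lies in $(r,\frac pq)$. Let $\Tw(M)$ consist of
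\begin{itemize}
\item the integer $1$, if $e_0\leq-2$;
\item every $q\geq2$ such that the $r_i$ have best upper approximations $\frac{p_i}q$ with $p_1+\dots+p_n=-e_0q+n-2$.
\end{itemize}
By results of Ghiggini \cite{Ghiggini} and Massot \cite{Massot}, in the form given by Cavallo and Matkovi\v c \cite[Theorem 1.3]{CM}, a positive integer $q$ lies in $\Tw(M)$ if and only if $-q$ is the maximal twisting number of a tight structure on $M$.

\begin{teo}\label{teo:sphere}
Let $M=M(e_0;r_1,\dots,r_n)$ with $n\geq3$ and $e(M)>0$. Then the components of $\Fol(M)$ are path connected and are in one-to-one correspondence with $\Tw(M)$.
\end{teo}

Cavallo and Matkovi\v c show that the twisting numbers can be read from the Ozsv\'ath-Szab\'o full path algorithm. This is a sequence of local moves at the vertices of a graph, and they match its outcome with best upper approximations. Our argument has a similar shape, with configurations of points on the fibres in place of characteristic vectors. Local moves bring every horizontal contact structure to a terminal configuration, and the terminal configurations are exactly those allowed by $\Tw(M)$. To distinguish them we use the truncation of the legs from \cite[Lemma 6.3]{CM}. Isotopy classes of horizontal contact structures were studied in \cite{Giroux,Massot}, but Theorem \ref{teo:main} needs deformations which stay horizontal, so we give a direct argument.

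Floer theory enters through the count. We refer to \cite{CM} for the canonical vector $V_{\rm can}$ of the standard graph and for the realised characteristic vectors, which correspond to the Stein structures obtained by Legendrian surgery on its blow-down.

\begin{cor}\label{cor:HF}
Let $M$ be as in Theorem \ref{teo:sphere}, and assume that it is not an $L$-space. The number of components of $\Fol(M)$ equals the number of realised characteristic vectors with the same $\mathrm{Spin}^c$-structure and Maslov grading as $V_{\rm can}$. It is at most two, unless the standard graph of $M$ contains that of a torus bundle.
\end{cor}

\subsection*{Applications}
Consider an action of the polygon group
\[\Gamma=\langle c_1,\dots,c_n\mid c_1^{a_1}=\dots=c_n^{a_n}=c_1\cdots c_n=1\rangle\]
on the circle. Lift $c_i$ to $\R$ with translation number $r_i\in[0,1)$; the product of the lifts is the translation by an integer $-e_0$. These invariants are locally constant and define a manifold $M=M(e_0;r_1,\dots,r_n)$, where we omit the $r_i$ which vanish.

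\begin{cor}\label{cor:polygon}
If $e(M)\neq0$, then the actions in $\Hom(\Gamma,\Diff^1_+(S^1))$ with these invariants form exactly $|\Tw(\pm M)|$ components, all path connected, where the sign is that of $e(M)$. When the $a_i$ are pairwise coprime, this describes all the components except the one consisting of the trivial action, and there are finitely many.
\end{cor}

This includes triangle groups, whose non-abelian representations in $\mathrm{PSL}(2,\R)$ and its covers are rigid. For closed surfaces we answer Mann's question in class $C^1$, for non-zero Euler number.

\begin{teo}\label{teo:surface}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and let $0<|e|\leq2g-2$. The subspace of $\Hom(\pi_1\Sigma,\Diff^1_+(S^1))$ with Euler number $e$ has exactly $1+q^{2g}$ components if $2g-2=q|e|$ for an integer $q\geq2$, and exactly one otherwise. All of them are path connected.
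\end{teo}

Our method does not cover Euler number zero. It also does not give deformations of class $C^r$ for $r\geq2$.

\subsection*{Sample computations}
We have
\[\Tw(-\Sigma(2,3,6k-1))=\{5,11,\dots,6k-7\}\quad\text{and}\quad\Tw(-\Sigma(2,3,6k+1))=\{1,7,\dots,6k-5\}\:,\]
so these manifolds carry exactly $k-1$ and $k$ deformation classes of horizontal $C^1$ foliations. For the two examples worked out in \cite{CM}, namely $-\Sigma(3,4,47)$ and $M(-2;\frac12,\frac12,\frac47,\frac6{11})$, the sets are $\{7,223\}$ and $\{1,3,5\}$, giving two and three classes.

\section{On the Liouville field of a horizontal plane field}\label{section:two}
In this section and the next we assume that $e(M)>0$. Let $Z$ generate the circle action. There is an invariant connection form $\theta_0$ with $d\theta_0=-\omega$, where $\omega$ is the pull-back of an area form on $B$ and $\theta_0\wedge\omega>0$.

\subsection{The curvature equation}
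A \emph{barrier} is a form $\theta=\theta_0+df$ with $f\in C^2(M)$ and $\theta(Z)>0$. Barriers form a convex set, and they all satisfy $d\theta=-\omega$.

Fix a barrier $\theta$ and a horizontal $C^1$ plane field $\xi$. Then $\xi=\ker(\theta+\beta)$ for a unique $C^1$ form $\beta$ with $\beta(Z)=0$. Define a $C^1$ vector field $X$ and continuous functions $D,Q$ by
\[\theta(X)=0\:,\qquad\iota_X\omega=\beta\:,\qquad\theta\wedge d\beta=D\,\theta\wedge\omega\:,\qquad\beta\wedge d\beta=Q\,\theta\wedge\omega\:.\]
We call $X$ the \emph{Liouville field} of $(\xi,\theta)$ and denote its flow by $\phi_s$. It is the vector field tangent to $\xi$ such that $\iota_X\omega=-\theta$ on $\xi$. Replacing $\theta$ by $\theta+df$ therefore adds to $X$ the field $X_f\in\xi$ with $\iota_{X_f}\omega=-df$ on $\xi$.

Since $\beta\wedge\omega=0$, every $C^1$ function $t$ satisfies
\begin{equation}\label{eq:F}
(\theta+t\beta)\wedge d(\theta+t\beta)=F(t)\,\theta\wedge\omega\:,\qquad\text{where}\quad F(t)=Xt+Dt+Qt^2-1\:.
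\end{equation}
Thus $\xi$ is integrable when $D+Q=1$, and positive contact when $D+Q>1$. Contracting the definitions of $D$ and $Q$ with $X$ gives
\begin{equation}\label{eq:Lie}
\mathcal L_X(\theta\wedge\omega)=D\,\theta\wedge\omega\:,\qquad\mathcal L_X\theta=-\beta\:,\qquad\mathcal L_X\beta=D\beta-Q\theta\:.
\end{equation}

All measures below are probability measures invariant under $\phi_s$.

\begin{lemma}\label{lemma:average}
If $a$ is continuous and $\int a\,d\mu>0$ for every measure $\mu$, then there is a smooth function $v>0$ with $Xv+av>0$.
\end{lemma}
\begin{proof}
Lowering $a$ slightly, we may assume that it is $C^1$. By compactness, its averages over orbit segments of some length $L$ are all positive. The function $\psi=\frac1L\int_0^L\int_0^sa\circ\phi_u\,du\,ds$ is $C^1$, and $X\psi+a$ is this average. Take a smooth $v$ which is $C^1$-close to $e^\psi$.
\end{proof}

\subsection{Tame zeros}
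Assume that $D+Q\geq1$. At a zero of $X$ we have $\beta=0$, hence $Q=0$ and $D\geq1$. The linearisation $dX$ has image in $\xi$ and trace $D$.

\begin{defin}
The pair $(\xi,\theta)$ is \emph{tame} if, at each zero of $X$, every eigenvalue of $dX$ has real part greater than $-D$.
\end{defin}

This condition is open for the $C^1$ topology on $X$. It is unchanged when $X$ is multiplied by a positive function.

\begin{lemma}\label{lemma:tame}
If $D+Q\geq1$, then $(\xi,\theta)$ becomes tame after an arbitrarily $C^0$-small change of the barrier. A smooth path of such pairs with tame endpoints becomes a smooth path of tame pairs after a change of the barriers which fixes the endpoints.
\end{lemma}
\begin{proof}
We work on $M$, or on $M\times[0,1]$ for a path. At a zero write $dX|_\xi=\frac D2I+J$ with $J$ traceless. The zeros where $\det dX|_\xi<0$ form a $C^1$ submanifold $K$ of codimension two, transverse to $\xi$. On $K$ the eigenvalues of $J$ are $\pm m$ with $m>\frac D2$. The zeros which are not tame form the compact subset of $K$ where $m\geq\frac{3D}2$, and for a path this subset misses the endpoints. Choose a continuous function $b:K\to[0,1)$, supported in a small compact neighbourhood of this subset, with
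\[\tfrac D2<(1-b)m<\tfrac{3D}2\:.\]

At $x\in K$ let $H_x$ be the quadratic form which has $T_xK$ in its kernel and whose Hamiltonian field on $\xi_x$ is $-bJ$. The $2$-jets $(0,0,H_x)$ satisfy Whitney's compatibility conditions, because $K$ is $C^1$ and $H$ is continuous. By \cite{Whitney} they are the jets along $K$ of a $C^2$ function $G$, which we may take supported near the support of $b$. In the same way we obtain a $C^2$ function $E$ comparable to the squared distance from $K$ near that support. Set $f=\chi(E)G$, where $0\leq\chi\leq1$, $\chi=1$ near $0$, $\chi=0$ on $[\epsilon,\infty)$ and $|s\chi'(s)|\leq\epsilon$. Then $df\to0$ uniformly as $\epsilon\to0$.

Parametrise a neighbourhood of $K$ by pairs $x\in K$ and $y\in\xi_x$. On the support of $f$ we have, uniformly,
\[X+X_f=\big(\tfrac D2I+(1-\chi b)J\big)y+o(|y|)+O(\epsilon|y|)\:.\]
The determinant of this matrix is negative and bounded away from zero, so no new zeros appear when $\epsilon$ is small. At the old zeros $J$ is replaced by $(1-b)J$, so they are tame. By openness we may finally approximate $f$ in $C^2$ by a smooth function.
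\end{proof}

\subsection{The bunching estimate}
\begin{lemma}\label{lemma:bunching}
Let $t>0$ be continuous and differentiable along $X$, with $F(t)=0$, and put $a=D+2tQ$.
\begin{enumerate}
\item If $\mu$ is ergodic and is not supported at a zero of $X$, then its Lyapunov exponents are $0$, $\lambda_u=\int t^{-1}d\mu$ and $\lambda_s=-\int tQ\,d\mu$. Moreover, $\int a\,d\mu=\lambda_u-\lambda_s$.
\item If $(\xi,\theta)$ is tame and $\int a\,d\mu>0$ for every $\mu$, then there is an $L>0$ such that
\begin{equation}\label{eq:bunching}
\|d\phi_{-L}(x)\|\,\exp\Big(-\int_{-L}^0a(\phi_ux)\,du\Big)<\frac12\qquad\text{for every }x\in M\:.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:F} and \eqref{eq:Lie} we have $\mathcal L_X(\theta+t\beta)=-tQ(\theta+t\beta)$. Hence the plane field $\ker(\theta+t\beta)$ is invariant, and the exponent of the quotient line is $\lambda_s$. The three exponents add up to $\int D\,d\mu$. So the two in the plane field add up to $\int(D+tQ)\,d\mu$, which equals $\lambda_u$ because $D+tQ=t^{-1}-X\log t$. One of these two is the exponent of $X$, which vanishes by recurrence. This proves (1).

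Replace $L$ by $s$ in the left side of \eqref{eq:bunching} and take the logarithm. This is a continuous subadditive cocycle. Its growth rate for an ergodic $\mu$ is $-\int a\,d\mu-\lambda_{\min}$, where $\lambda_{\min}$ is the smallest exponent. In case (1),
\[\int a\,d\mu+\lambda_{\min}=\min\{\lambda_u-\lambda_s,\lambda_u\}>0\:.\]
If $\mu$ is supported at a zero, then $a=D$ there and the same quantity is positive by tameness. On a compact space, the uniform growth rate of a continuous subadditive cocycle is the maximum of its growth rates over ergodic measures \cite{Schreiber}. This gives (2).
\end{proof}

Inequality \eqref{eq:bunching} persists under $C^1$-small changes of $X$ and $C^0$-small changes of $a$. By iteration, it implies that the same expression with $s$ in place of $L$ decays exponentially in $s$.

\section{The correspondence with contact structures}\label{section:three}
\subsection{From contact structures to foliations}
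The next proof is the argument of the $C^1$ section theorem \cite{HPS}.

\begin{prop}\label{prop:canonical}
Let $(\xi,\theta)$ be a smooth tame pair with $\xi\in\Cont(M)$. There is a unique continuous function $t:M\to(0,1)$ which solves $F(t)=0$ along the orbits of $X$, and $\int(D+2tQ)\,d\mu>0$ for every $\mu$. The function $t$ is $C^1$, so that
\[\F(\xi,\theta):=\ker(\theta+t\beta)\in\Fol(M)\:.\]
A smooth path of tame pairs gives a continuous path in $\Fol(M)$.
\end{prop}
\begin{proof}
Along an orbit, $F(t)=0$ is the Riccati equation $\dot t=1-Dt-Qt^2$. Its right side is positive at $t=0$ and negative at $t=1$. The time-one maps are therefore M\"obius maps sending $[0,1]$ into a fixed compact subinterval of $(0,1)$, and they contract the hyperbolic metric of $(0,1)$ uniformly. This gives a unique continuous invariant section $t$, which attracts all solutions in $[0,1]$ exponentially fast. The derivative of the time-$s$ map at this section is $\exp(-\int a)$, where $a=D+2tQ$. Hence $\int a\,d\mu>0$ for every $\mu$, and Lemma \ref{lemma:bunching} applies.

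Let $t_s(x)$ be the value at $x$ of the solution which equals $\frac12$ at $\phi_{-s}x$. It is smooth in $x$, and $|t_s-t|\leq Ce^{-ks}$ for some $C,k>0$. Differentiating the equation gives
\[dt_s=-\int_0^s\exp\Big(-\int_0^u(D+2t_{s-u'}Q)\circ\phi_{-u'}\,du'\Big)\,\phi_{-u}^*\big(t_{s-u}\,dD+t_{s-u}^2\,dQ\big)\,du\:.\]
The inner integral differs from $\int_0^ua\circ\phi_{-u'}\,du'$ by a bounded amount. By \eqref{eq:bunching}, the outer integrand decays exponentially in $u$, uniformly in $s$. So $dt_s$ converges uniformly, and $t$ is $C^1$. Along a compact path of pairs all these bounds are uniform, which gives continuity.
\end{proof}

\subsection{Removing repelling orbits}
We now start from $\xi\in\Fol(M)$, so that $t=1$ solves $F(t)=0$ and $a=1+Q$. Call an ergodic measure \emph{bad} if $\int(1+Q)\,d\mu\leq0$. Such a measure is not supported at a zero, because $Q$ vanishes there. By Lemma \ref{lemma:bunching} its exponents transverse to the flow are $\lambda_u=1$ and $\lambda_s\geq1$. For a periodic orbit, $\lambda_s$ is the logarithm of the derivative of the holonomy of $\xi$, divided by the period.

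\begin{lemma}\label{lemma:bad}
There are finitely many bad measures, and each is supported on a hyperbolic repelling periodic orbit.
\end{lemma}
\begin{proof}
We use Liao's rescaled Poincar\'e maps; see \cite[Section 2]{GY}. For each $L$ there is a $\delta>0$ with the following property. At every regular point $x$, the flow for time close to $-L$ defines a map from the normal disc of radius $\delta|X(x)|$ to the normal plane at $\phi_{-L}x$. After rescaling the source and the target by $|X|$, these maps have equicontinuous derivatives.

Let $\mu$ be bad. The rescaling changes the logarithm of the derivative by a bounded coboundary, so it does not change the exponents. Hence, for $L$ large, the logarithm of the norm of the derivative at the centre has negative mean. By Birkhoff's theorem and equicontinuity, for a set of points $x$ of positive measure the compositions of these maps contract a small disc around $x$ exponentially. Take such an $x$ which is recurrent. A close return gives a contraction of the disc into itself. So the backward orbit of $x$ converges to a repelling periodic orbit, and by recurrence $x$ lies on it.

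Suppose that there are infinitely many bad orbits. Their measures accumulate at some $\mu$ with $\int(1+Q)\,d\mu\leq0$. Repelling orbits are countable, so by ergodic decomposition $\mu$ gives positive mass to a bad orbit $C$. However, $C$ has a neighbourhood which meets no other periodic orbit, and this neighbourhood must have measure zero. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:good}
For every $\xi\in\Fol(M)$ there is a smooth barrier $\theta$ such that $(\xi,\theta)$ is tame and $\int(1+Q)\,d\mu>0$ for every $\mu$.
\end{prop}
\begin{proof}
Start with any barrier, and let $C$ be a bad orbit. The leaves of $\xi$ and the curve $C$ are of class $C^2$. Take a thin annulus $A$ around $C$ in its leaf. The flow repels from $C$ inside $A$. So, shrinking $A$, we find a $C^2$ function $y$ on $A$ which vanishes transversally, exactly on $C$, and such that $Xy$ has the sign of $y$. Indeed, for any defining function $y_0$ of $C$ the continuous function $Xy_0/y_0$ has positive mean on $C$, and we multiply $y_0$ by a function given by Lemma \ref{lemma:average}.

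Choose a small solid torus $N$ around $C$, with $X$ pointing strictly outwards along $\partial N$. The holonomy of $C$ is a hyperbolic germ. For $N$ small, it follows that a leafwise closed curve in $N$ either has trivial holonomy or lies in $A$.

Near $C$ use coordinates $(p,\tau)$, where $p\in A$ and $\tau$ is the time of the flow of $Z$. Set
\[f=\psi(y(p))\,\chi(\tau)\:,\]
where $\chi=1$ near $0$, and both factors have such small support that $f$ is supported in the interior of $N$. Along $C$ the field $X_y$ is non-zero and tangent to $C$. Choose $\psi'(0)$ so that $X+\psi'(0)X_y$ is opposite to $X$ along $C$. Since $\sup|\psi|$ can still be made arbitrarily small, we may assume that $\theta+df$ is a barrier.

On $A$ the new Liouville field is $X'=X+\psi'(y)X_y$, and $X'y=Xy$. Its only periodic orbit in $A$ is therefore $C$, run backwards. This orbit has contracting holonomy, so it is not bad. Hence $X'$ has no bad orbit in $N$. No periodic orbit crosses $\partial N$, and $X'=X$ outside $N$. We do this in disjoint neighbourhoods of all the bad orbits. By Lemma \ref{lemma:bad}, the new barrier has no bad measure.

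Fix a defining form $\alpha$ of $\xi$ and write $d\alpha=\kappa\wedge\alpha$ with $\kappa$ continuous. Then $\mathcal L_X\alpha=\kappa(X)\alpha$, so $\int Q\,d\mu=-\int\kappa(X)\,d\mu$ for every barrier. By Lemma \ref{lemma:average}, the absence of bad measures is equivalent to the existence of a smooth $v>0$ with $Xv+(1-\kappa(X))v>0$. This condition is $C^0$-open in $X$. We can thus apply Lemma \ref{lemma:tame}, and then smooth the barrier, without losing it.
\end{proof}

\subsection{From foliations to contact structures}
For $\xi=\ker\alpha\in\Fol(M)$, let $\Lambda(\alpha)$ be the set of $C^1$ forms $\gamma$ with
\[\gamma(Z)=0\qquad\text{and}\qquad\alpha\wedge d\gamma+\gamma\wedge d\alpha>0\:.\]
This set is open and convex. It is not empty: with the barrier of Proposition \ref{prop:good}, Lemma \ref{lemma:average} gives a smooth $v>0$ with
\begin{equation}\label{eq:v}
Xv+(1+Q)v>0\:,
\end{equation}
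and then $v\beta\in\Lambda(\theta+\beta)$ by \eqref{eq:F}.

If $\gamma\in\Lambda(\alpha)$, then $\alpha+\epsilon\gamma$ is a positive contact form for all $\epsilon\in(0,\epsilon_0]$. The bound $\epsilon_0$ is uniform under $C^1$-small changes of $\gamma$ and of the integrable form $\alpha$. Smoothing $\alpha+\epsilon\gamma$ therefore gives a class $c(\xi)\in\pi_0\Cont(M)$, which is independent of the choices and locally constant in $\xi$.

We need the following form of Friedrichs' commutator lemma.

\begin{lemma}\label{lemma:smooth}
Let $\theta$ be a smooth barrier and $\ker(\theta+\beta)\in\Fol(M)$. There is a smooth family of smooth forms $\beta_\delta$, for small $\delta>0$, with $\beta_\delta(Z)=0$ and $\beta_\delta\to\beta$ in $C^1$, such that $F_\delta=D_\delta+Q_\delta-1$ satisfies
\[\|F_\delta\|_{C^0}=O(\delta)\:,\qquad\|dF_\delta\|_{C^0}=o(1)\:,\qquad\|dD_\delta\|_{C^0}+\|dQ_\delta\|_{C^0}=o(\delta^{-1})\:.\]
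\end{lemma}
\begin{proof}
Let $S_\delta$ be the smoothing operator given by a partition of unity and convolution with a mollifier $\rho_\delta$ in charts. For a $C^1$ function $u$ we have $S_\delta u-u=O(\delta)$, $S_\delta u\to u$ in $C^1$ and $\|S_\delta u\|_{C^2}=o(\delta^{-1})$. Write $\beta=\sum u_k\sigma_k$, where the $\sigma_k$ are smooth forms vanishing on $Z$, and set $\beta_\delta=\sum(S_\delta u_k)\sigma_k$. The last estimate follows.

Call a family of functions \emph{negligible} if it is $O(\delta)$ in $C^0$ and tends to zero in $C^1$. In a chart, for $u\in C^1$ and $w\in C^0$, the commutator
\[u\,(w*\rho_\delta)-(uw)*\rho_\delta=\int\big(u(x)-u(x')\big)w(x')\rho_\delta(x-x')\,dx'\]
is negligible. Indeed, its differential is the sum of two terms, which converge uniformly to $w\,du$ and $-w\,du$. It follows that $YS_\delta u-S_\delta Yu$ is negligible for every $C^1$ vector field $Y$ and $u\in C^1$. The products $(S_\delta u_l-u_l)\,dS_\delta u_k$ are negligible as well.

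Now $D+Q-1$ is a polynomial in the $u_k$ with smooth coefficients, plus a sum of terms $Yu_k$, where $Y$ is a smooth field or the product of one with some $u_l$. Hence $F_\delta=F_\delta-S_\delta(D+Q-1)$ is negligible.
\end{proof}

\begin{prop}\label{prop:path}
Every $\xi\in\Fol(M)$ is joined by a path in $\Fol(M)$ to a foliation $\F(\xi^+,\theta)$, where $(\xi^+,\theta)$ is a smooth tame pair and $\xi^+$ represents $c(\xi)$.
\end{prop}
\begin{proof}
Take $\theta$ from Proposition \ref{prop:good}, $v$ as in \eqref{eq:v} and $\beta_\delta$ from Lemma \ref{lemma:smooth}. Fix a small $\epsilon>0$ and put
\[\xi^+_\delta=\ker\big(\theta+(1+\epsilon v)\beta_\delta\big)\:.\]
For small $\delta$ this is a smooth positive contact structure which represents $c(\xi)$, and $(\xi^+_\delta,\theta)$ is tame. Write $\F(\xi^+_\delta,\theta)=\ker(\theta+(1+w_\delta)\beta_\delta)$. By Proposition \ref{prop:canonical} this is a continuous path for $\delta>0$. It remains to prove that $w_\delta\to0$ in $C^1$.

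By \eqref{eq:F}, the function $w=w_\delta$ solves
\begin{equation}\label{eq:w}
X_\delta w+(D_\delta+2Q_\delta)w+Q_\delta w^2+F_\delta=0\:.
\end{equation}
Fix a large $K$. By \eqref{eq:v} and the bound $F_\delta=O(\delta)$, for small $\delta$ the left side is positive at $w=K\delta v$ and negative at $w=-K\delta v$. The region between these two functions is therefore forward invariant for the Riccati equation. All its solutions are attracted to $w_\delta$, so $|w_\delta|\leq K\delta v$.

Differentiate \eqref{eq:w}. In integrated form along orbits, we obtain
\[\mathcal L_{X_\delta}dw_\delta+a_\delta\,dw_\delta=-dF_\delta-w_\delta\,d(D_\delta+2Q_\delta)-w_\delta^2\,dQ_\delta\:,\]
where $a_\delta=D_\delta+2(1+w_\delta)Q_\delta$. The right side tends to zero uniformly, by Lemma \ref{lemma:smooth}. Moreover, $X_\delta\to X$ in $C^1$ and $a_\delta\to1+Q$ uniformly. Lemma \ref{lemma:bunching} applies to $(\xi,\theta)$ with $t=1$, so \eqref{eq:bunching} holds for $(X_\delta,a_\delta)$ with a fixed $L$. Integrating over time $L$ gives
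\[\|dw_\delta\|_{C^0}\leq\tfrac12\|dw_\delta\|_{C^0}+o(1)\:.\]
The norm is finite because $w_\delta$ is $C^1$, and so it tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Suppose that $c(\xi_0)=c(\xi_1)$. By Proposition \ref{prop:path}, each $\xi_j$ is joined to some $\F(\xi^+_j,\theta_j)$, and $\xi^+_0$ and $\xi^+_1$ are joined in $\Cont(M)$. Since barriers form a convex set, the two pairs are joined by a smooth path, which we make tame by Lemma \ref{lemma:tame}. Proposition \ref{prop:canonical} then joins the two foliations. Thus the fibres of the locally constant map $c$ are path connected. This proves injectivity, and shows that the path components are open.

For surjectivity take $\xi\in\Cont(M)$, and choose a smooth barrier such that $(\xi,\theta)$ is tame. Let $t$ and $a=D+2tQ$ be as in Proposition \ref{prop:canonical}. For every $C^1$ function $u>0$ we have
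\[u^2F(t+u^{-1})=-Xu+au+Q\:.\]
This is positive for $u_0=(1-t)^{-1}$, which corresponds to $\xi$. By Lemma \ref{lemma:average} there is a $v>0$ with $Xv+av>0$. Then the expression stays positive for $u_s=u_0+sv^{-1}$ and all $s\geq0$. So $\xi$ is joined through horizontal contact structures to $\ker(\theta+t\beta+u_s^{-1}\beta)$. As $s\to\infty$, the forms $su_s^{-1}\beta$ converge in $C^1$ to $v\beta\in\Lambda(\theta+t\beta)$. Hence $\xi$ represents $c(\F(\xi,\theta))$.
\end{proof}

\section{The classification of horizontal contact structures}\label{section:four}
In this section $e(M)$ is arbitrary. We write $T$ for the unit translation of $\R$ and $\rot$ for the translation number.

\subsection{Holonomy along a graph}
Let $g$ be the genus of $B$. Choose points $x_1,\dots,x_n$ which include the cone points, with $n\geq1$ and $2g-2+n>0$. Let $\Delta_i$ be a small disc centred at $x_i$, and let $S$ be the complement of these discs. Fix a trivialisation of the fibration over $S$ and a trivalent spine $R\subset S$. The graph $R$ has $2(2g-2+n)$ vertices and one face around each $x_i$, whose boundary we always run clockwise.

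The solid torus over $\Delta_i$ carries closed forms which are positive on the fibres and have period $1$ on the regular ones. The holonomy of their kernels around $\partial\Delta_i$ is conjugate to the translation by a rational number $\varrho_i$, and $\sum\varrho_i=e(M)$. For $M(e_0;r_1,\dots,r_n)$ we may take $\varrho_i=r_i$ for $i<n$ and $\varrho_n=r_n+e_0$.

In polar coordinates $(s,\vartheta)$ on a disc, with $\vartheta$ clockwise, transport along the radii puts a horizontal plane field in the form
\begin{equation}\label{eq:polar}
\ker\big(dz-f(s,\vartheta,z)\,d\vartheta\big)\:,\qquad f|_{s=0}=0\:.
\end{equation}
It is positive contact when $\partial_sf>0$ for $s>0$. In that case the clockwise holonomy around a disc moves every point upwards, and it increases with the disc.

Let $\mathcal H$ be the set of non-decreasing left-continuous maps $\R\to\R$ commuting with $T$. Filling in the jumps turns their graphs into curves. We give $\mathcal H$ the Hausdorff topology on these curves, and define $A^{-1}$ by reflecting the curve of $A$. After a rotation by $45^\circ$ the curves are the graphs of periodic $1$-Lipschitz functions. In this way $\mathcal H$ is convex, and the diffeomorphisms form a dense convex subset.

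A \emph{connection} on $R$ assigns a map $A_\eta\in\mathcal H$ to each oriented edge, with $A_{\overline\eta}=A_\eta^{-1}$. Let $h_i$ be the composition of these maps around the $i$-th face, and set
\[\U(\varrho)=\{A\mid\rot h_i>\varrho_i\text{ for }i=1,\dots,n\}\:.\]
We have $\rot h_i>\varrho_i$ if and only if $h_i^k(z)>z+m$ for some $z$ and some integers $k\geq1$ and $m>k\varrho_i$. Since $h_i^k(z)$ is lower semicontinuous in $A$, the set $\U(\varrho)$ is open. Its path components are therefore the same as those of its subset of connections by diffeomorphisms. By \eqref{eq:polar}, applied in a uniformising chart of each face, holonomy along $R$ maps $\Cont(M)$ to $\U(\varrho)$.

\begin{lemma}\label{lemma:holonomy}
Holonomy induces a bijection $\pi_0\Cont(M)\to\pi_0\U(\varrho)$, and its image is dense in $\U(\varrho)$.
\end{lemma}
\begin{proof}
Fix a small closed disc $O\subset\Delta_1$ near $x_1$ and not containing it. Let $\mathcal C$ be the space of smooth forms $\alpha$ with $\alpha(Z)=1$ and $\alpha\wedge d\alpha\geq0$, with strict inequality over $O$.

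Every compact family in $\mathcal C$ can be perturbed into $\Cont(M)$. To see this, take a function $u$ on $B$ with positive Laplacian outside the interior of $O$, and pull back $\gamma=e^{Ku}\star du$. Outside $O$, the form $\alpha\wedge d\gamma+\gamma\wedge d\alpha$ is at least $e^{Ku}(\Delta u+K|du|^2-C|du|)$ times the volume form, with $C$ independent of $K$. This is positive for large $K$, so $\alpha+\epsilon\gamma$ is contact for small $\epsilon>0$. In particular, $\pi_0\mathcal C=\pi_0\Cont(M)$.

We now build a model in $\mathcal C$ for each $A\in\U(\varrho)$ given by diffeomorphisms. Fix a smooth map $\pi:S\to R$ which collapses neighbourhoods of the vertices to points and bands to edges. Extend it to collars of the $\partial\Delta_i$, constant along the radii. Choose a smooth horizontal line field over each edge with holonomy $A_\eta$, trivial near the vertices. Pulling back by $\pi$ gives a foliation over $S$ and the collars.

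For large $N$, the diffeomorphism $k=\frac1N\sum_{j<N}h_i^j$ satisfies $k\circ h_i-k=\frac1N(h_i^N-\mathrm{id})>\varrho_i$. Interpolate between $k$ and $k\circ h_i-\varrho_i$ along $\partial\Delta_i$, and extend inwards. This gives a closed form $dz$ as above over $\Delta_i$, radially constant on the collar, which is positive on the clockwise leaves of the boundary torus. Take radii tangent to $\ker dz$. On the collar the foliation is then $\ker(dz-f_i(\vartheta,z)d\vartheta)$ with $f_i>0$. Extend it over $\Delta_i$ as
\[\ker\big(dz-\chi(s)f_i\,d\vartheta\big)\:,\]
where $\chi$ increases from $0$ near the centre to $1$ on the collar, and $\chi'>0$ over $O$.

The line fields with a given holonomy form a convex set, when described by the heights of their integral curves. The admissible forms $dz$ also form a convex set, and admissibility is an open condition. Hence the models define a map $\pi_0\U(\varrho)\to\pi_0\mathcal C$. Perturbing a model gives a contact structure with holonomy arbitrarily close to $A$. This proves density and surjectivity.

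Finally, let $\xi\in\Cont(M)$. Homotope the identity of $B$, through smooth maps with non-negative Jacobian which are the identity near $O$ and the $x_i$, to a map extending $\pi$. Pulling back $\xi$ gives a path in $\mathcal C$. Its endpoint has the form \eqref{eq:polar} over each $\Delta_i$, with $\partial_sf\geq0$ and with positive boundary value $f_i$. Linear interpolation between $f$ and $\chi f_i$ joins it in $\mathcal C$ to a model for the holonomy of $\xi$. This proves injectivity.
\end{proof}

\subsection{Diagrams and moves}
We use staircase maps, as in the algorithm of Calegari and Walker \cite{CW}. At each vertex, label the outgoing edges by $j\in\Z/3$ so that a face arriving through $j$ leaves through $j+1$. We call $(j,j+1)$ a \emph{corner}.

\begin{defin}
A \emph{diagram} is a connection given by non-empty discrete $T$-invariant sets $P_\eta\subset\R$, one for each oriented edge. The map $A_\eta$ sends the components of $\R\setminus P_\eta$ bijectively, in order, to the points of $P_{\overline\eta}$, and the three sets at each vertex are disjoint. The \emph{weight} of an edge is $|P_\eta/\Z|=|P_{\overline\eta}/\Z|$.
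\end{defin}

Diagrams are dense among connections. At each vertex the three sets spell a periodic word in $1,2,3$. A corner $(j,j+1)$ gives a \emph{corner map}, the restriction of $A_{j+1}$ to $P_j$. It depends only on the relative order of $P_j$ and $P_{j+1}$. The number $\rot h_i$ is the translation number of the composition of the corner maps around the face. We use two moves, performed $T$-equivariantly.

\emph{Deletion.} Suppose that the word contains $jj$, with points $y<y'$. Slide $y$ up to $y'$. The point $A_j((y,y'))$ then disappears from the set at the other end of the edge. It was not in the image of a corner map, and $y$ and $y'$ had the same image under theirs. So no $\rot h_i$ changes, and the total weight drops.

\emph{Swap.} Slide two consecutive points with different labels past each other. The labels form a corner $(j,j+1)$, and only its corner map changes, at one point modulo $T$. The swap is \emph{raising} if the point of $P_j$ ends up above the other one, in which case its image moves up by one step. Otherwise it is \emph{lowering}. When the two points coincide, left-continuity gives the lower of the two corner maps. Hence a raising swap stays in $\U(\varrho)$, and a lowering swap does so if its result lies in $\U(\varrho)$.

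A diagram is \emph{positive of weight $q$} if the word at every vertex is $(321)^q$, read upwards over one period. We may then slide the points until they are equally spaced, at distance $\frac1{3q}$. Now $A_\eta$ collapses each component of $\R\setminus P_\eta$ to its midpoint and then translates by some $\tau_\eta$, and $\tau_{\overline\eta}=-\tau_\eta$. A point of $P_j$ lies $\frac1{6q}$ below the midpoint of its component for $P_{j+1}$, and $\frac1{6q}$ above the one for $P_{j-1}$. So the holonomy along a closed path without backtracking has translation number
\begin{equation}\label{eq:turn}
\sum_\eta\tau_\eta+\frac1{6q}\Big(\#\{\text{turns from $j$ to $j+1$}\}-\#\{\text{turns from $j$ to $j-1$}\}\Big)\:.
\end{equation}
The corner maps are bijections, so $\rot h_i=\frac{p_i}q$ for some integer $p_i$. Summing \eqref{eq:turn} over the faces gives
\begin{equation}\label{eq:sum}
p_1+\dots+p_n=2g-2+n\:.
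\end{equation}
A positive diagram in $\U(\varrho)$ is \emph{terminal} if $q=1$, or if every $\frac{p_i}q$ is a best upper approximation for $\varrho_i$.

\begin{prop}\label{prop:terminal}
Every path component of $\U(\varrho)$ contains a terminal diagram. Two terminal diagrams of the same weight $q$ lie in the same component, after adding to the $\tau_\eta$ of one of them a cocycle representing a class in $H^1(B;\frac1q\Z)$. This class can be prescribed up to coboundaries only, and adding a coboundary does not change the component.
\end{prop}
\begin{proof}
Choose a diagram of least total weight in the component. No word contains $jj$, by deletion. No word contains $jkj$ either. Indeed, of the two swaps which move $k$ past a neighbouring $j$, one is raising, and it creates $jj$. So each word is $(123)^q$ or $(321)^q$, with the same $q$ everywhere because $R$ is connected.

In $(123)^q$ every swap is raising. For $q\geq2$ a swap creates a subword $jkj$, against minimality. For $q=1$ it turns the word into $321$. We may thus assume that the diagram is positive.

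Let $q\geq2$, and perform a lowering swap at a corner of the $i$-th face. This also creates a subword $jkj$, so by minimality it must leave $\U(\varrho)$. Number the points at this corner by the integers, with the swapped ones being the multiples of $q$. The new holonomy adds $p_i-1$ to the multiples of $q$ and $p_i$ to the other integers. If $\gcd(p_i,q)>1$, some orbit avoids $q\Z$ and $\rot h_i$ is unchanged, which is impossible. Hence there are integers $l_i,m_i$ with
\begin{equation}\label{eq:Farey}
l_ip_i-m_iq=1\:,\qquad1\leq l_i<q\:.
\end{equation}
The orbit of $0$ first returns to $q\Z$ after $l_i$ steps, at $m_iq$. So the new translation number is $\frac{m_i}{l_i}$, and we must have $\frac{m_i}{l_i}\leq\varrho_i$. By \eqref{eq:Farey}, $\frac{m_i}{l_i}$ is the largest fraction below $\frac{p_i}q$ with denominator at most $q$. Thus $\frac{p_i}q$ is a best upper approximation for $\varrho_i$, and the diagram is terminal.

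For $q\geq2$ the weight determines the $p_i$. For $q=1$, a lowering swap at one corner of a vertex, followed by a raising swap at another, moves a unit from one $p_i$ to that of an adjacent face. This is allowed when $p_i-1>\varrho_i$, and a face which has received a unit can pass it on. So any two solutions of \eqref{eq:sum} with $p_i>\varrho_i$ are related by such moves.

Finally, consider two positive diagrams with the same $q$ and $p_i$. We may assume that they have the same sets $P_\eta$. Their $\tau_\eta$ then differ by a cochain with values in $\frac1q\Z$ which vanishes around each face, that is, by a cocycle on the underlying surface of $B$. Sliding all the points at one vertex by $\frac1q$ adds the coboundary of that vertex.
\end{proof}

Conversely, changing the $\tau_\eta$ by multiples of $\frac1q$ realises every solution of \eqref{eq:sum}. For $M=M(e_0;r_1,\dots,r_n)$, after replacing $p_n$ by $p_n-e_0q$, we conclude that a terminal diagram of weight $q$ exists if and only if $q\in\Tw(M)$.

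\subsection{The weight is an invariant}
Suppose that $B$ is Euclidean or hyperbolic. The fibration lifts to a circle bundle over the universal cover $\widetilde B$, which is a plane. For $\xi\in\Cont(M)$ and an embedded disc $\Delta\subset\widetilde B$, let $H_\Delta(\xi)$ be the clockwise holonomy around $\partial\Delta$, lifted to $\R$ by a trivialisation over $\Delta$. Set
\[\nu(\xi)=\sup_\Delta\rot H_\Delta(\xi)\in(0,\infty]\:.\]
By \eqref{eq:polar}, $\rot H_\Delta$ is non-decreasing in $\Delta$. So $\nu$ can be computed along any exhaustion of $\widetilde B$ by discs.

\begin{lemma}\label{lemma:nu}
The function $\nu$ is constant along paths in $\Cont(M)$.
\end{lemma}
\begin{proof}
Let $\Delta_N$ be concentric round discs of radius $N\geq1$. Cut $\Delta_{N+1}\setminus\Delta_N$ along radii into sectors whose inner arcs have length between $1$ and $2$. Up to deck transformations, these sectors lie in a compact family of non-degenerate discs, independent of $N$. Hence there is a $\delta>0$ such that $\xi$-transport along the other three sides of a sector exceeds $\xi$-transport along its inner arc by at least $\delta$.

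If $\xi'$ is close enough to $\xi$, the two transports along an inner arc differ by less than $\delta$. Composing over all the sectors, the radial sides cancel, and we obtain
\[\rot H_{\Delta_N}(\xi')\leq\rot H_{\Delta_{N+1}}(\xi)\:.\]
Thus $\nu(\xi')\leq\nu(\xi)$. The constants are uniform along a compact path, so the opposite inequality holds too.
\end{proof}

\begin{prop}\label{prop:invariant}
If $g=0$, terminal diagrams of different weights lie in different components of $\U(\varrho)$.
\end{prop}
\begin{proof}
Suppose that terminal diagrams $A$ and $A'$ of weights $q<q'$ are joined in $\U(\varrho)$. Denote their translation numbers by $\frac{p_i}q$ and $\frac{p'_i}{q'}$. Let $l_i,m_i$ satisfy \eqref{eq:Farey} for $\frac{p_i'}{q'}$, and put $\varrho'_i=\frac{m_i}{l_i}\leq\varrho_i$. Then $\U(\varrho)\subset\U(\varrho')$, so the two diagrams are joined in $\U(\varrho')$.

Let $M'$ be the Seifert fibred space with invariants $\varrho_i'$. Its base $B'$ has cone orders $l_i$ and Euler characteristic $\chi=2-n+\sum l_i^{-1}$. We have
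\begin{equation}\label{eq:faces}
l_i\,\frac{p'_i}{q'}-m_i=\frac1{q'}\qquad\text{and}\qquad l_i\,\frac{p_i}q-m_i\geq\frac1q\:.
\end{equation}
Dividing by $l_i$ and using \eqref{eq:sum} gives $-\chi/q'=\sum\varrho'_i\leq-\chi/q$. Hence $\chi\leq0$, and $\nu$ is defined on $\Cont(M')$.

By Lemma \ref{lemma:holonomy}, we can choose $\xi,\xi'\in\Cont(M')$ with holonomies arbitrarily close to $A$ and $A'$, and they are joined by a path. A connection close to a diagram sends the complement of a small neighbourhood of $P_\eta$ into a small neighbourhood of $P_{\overline\eta}$, in the same way as the diagram does. The two therefore have the same translation number along every closed path without backtracking.

Lift the graph to $\widetilde B'$. The holonomy around a lift of the $i$-th face is $h_i^{l_i}T^{-m_i}$. By \eqref{eq:faces} we obtain $\nu(\xi)\geq\frac1q$, while for $\xi'$ every lifted face has translation number exactly $\frac1{q'}$.

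Since the graph is trivalent, $\widetilde B'$ is exhausted by embedded discs which are unions of faces. Let $\Delta$ be such a disc, with $k$ faces. The part of the graph contained in $\Delta$ has Euler characteristic $1-k$, so it has $2(k-1)$ vertices of valence three. Compare \eqref{eq:turn} for $\partial\Delta$ with its sum over the $k$ faces. The terms $\tau_\eta$ of the interior edges cancel. Each vertex of valence three contributes $\frac3{6q'}$ more to the faces than to $\partial\Delta$, whether it is interior or on the boundary. Each other vertex contributes equally to both. Hence
\[\rot H_\Delta(\xi')=\frac k{q'}-2(k-1)\cdot\frac3{6q'}=\frac1{q'}\:.\]
Thus $\nu(\xi')=\frac1{q'}<\frac1q\leq\nu(\xi)$, contradicting Lemma \ref{lemma:nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:sphere}]
By Theorem \ref{teo:main} and Lemma \ref{lemma:holonomy}, the components of $\Fol(M)$ are path connected and correspond to the path components of $\U(\varrho)$. Since $H^1(S^2)=0$, Propositions \ref{prop:terminal} and \ref{prop:invariant} identify these with the weights of the terminal diagrams, which form the set $\Tw(M)$.
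\end{proof}

\section{Applications}\label{section:five}
\subsection{The Heegaard Floer count}
\begin{proof}[Proof of Corollary \ref{cor:HF}]
By \cite[Theorems 1.5 and 7.2]{CM}, the number of negative twisting numbers of $M$ equals the number of realised vectors in the statement. By \cite[Theorem 6.4 and Remark 6.6]{CM}, it is at most two when the standard graph does not contain that of a torus bundle. The claim follows from Theorem \ref{teo:sphere}.
\end{proof}

\subsection{Actions on the circle}
Let $\Rep(M)$ be the space of actions of $\pi_1M$ on $\R$ by orientation-preserving $C^1$ diffeomorphisms in which the regular fibre acts as $T$.

\begin{lemma}\label{lemma:rep}
Suppose that $e(M)>0$. Holonomy induces a bijection $\pi_0\Fol(M)\to\pi_0\Rep(M)$, and the path components of $\Rep(M)$ are open.
\end{lemma}
\begin{proof}
If $\pi_1M$ is finite, both spaces are empty. Otherwise the universal cover of $M$ is $\widetilde B\times\R$, with $\widetilde B$ a plane, and $\gamma\in\pi_1M$ acts by $(x,z)\mapsto(\gamma x,z+\tau_\gamma(x))$. A foliation with holonomy $\rho$ is described by the height $u(x,\ell)$ of the leaf $\ell$ over $x$. The function $u$ satisfies the following conditions:
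\[u\text{ and }d_xu\text{ are }C^1\:,\qquad\partial_\ell u>0\:,\qquad u(\gamma x,\rho(\gamma)\ell)=u(x,\ell)+\tau_\gamma(x)\:.\]
Conversely, every such $u$ defines an element of $\Fol(M)$. For a fixed $\rho$ these conditions are convex. They have the solution
\[u(x,\ell)=\sum_{\gamma\in\pi_1^{\rm orb}B}\psi(\gamma x)\big(\rho(\gamma)\ell-\tau_\gamma(x)\big)\:,\]
where $\psi$ is a smooth, non-negative, compactly supported function whose translates add up to $1$. The summands do not depend on the lift of $\gamma$ to $\pi_1M$, and $u$ depends continuously on $\rho$. The holonomy is defined up to conjugation in a path connected group. This gives the bijection, and openness follows from Theorem \ref{teo:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polygon}]
The actions with the given invariants form the space $\Rep(M)$. Conjugating by a reflection, we may assume that $e(M)>0$. If fewer than three $r_i$ are non-zero there is no such action, and we set $\Tw(M)=\emptyset$. Otherwise we apply Lemma \ref{lemma:rep} and Theorem \ref{teo:sphere}.

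If the $a_i$ are pairwise coprime, then $e(M)=0$ forces every $r_i$ to vanish, and the action is trivial. There are finitely many choices for the $r_i$. Finally, \eqref{eq:sum} shows that $q\,|e(M)|<n-2$ for every $q\in\Tw(\pm M)$. This bounds both $e_0$ and $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:surface}]
We may assume that $e>0$. Let $M$ be the circle bundle over $\Sigma$ with $e(M)=e$. The actions with Euler number $e$ form the quotient of $\Rep(M)$ by $H^1(\Sigma;\Z)$, which acts by changing the lifts of the generators. This action is induced by bundle automorphisms of $M$, and on $\U(\varrho)$ it adds integral cocycles to the $\tau_\eta$. By Theorem \ref{teo:main} and Lemmas \ref{lemma:holonomy} and \ref{lemma:rep}, the components of the quotient are path connected and correspond to $\pi_0\U(\varrho)/H^1(\Sigma;\Z)$.

Take $n=1$ and $\varrho_1=e$. Equation \eqref{eq:sum} gives $p_1=2g-1$. For $q\geq2$, the only best upper approximation for the integer $e$ with denominator $q$ is $e+\frac1q$. So a terminal diagram has either $q=1$ or $qe=2g-2$. By Proposition \ref{prop:terminal}, those of weight $q$ give at most $|H^1(\Sigma;\Z/q)|=q^{2g}$ components. This is the required upper bound.

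For the lower bound, there are representations in $\mathrm{PSL}(2,\R)$ with Euler number $e$ \cite{Goldman}. If $qe=2g-2$ with $q\geq2$, there are also $q^{2g}$ families of lifts of Fuchsian representations to the $q$-fold cover of $\mathrm{PSL}(2,\R)$. All these actions are smooth. Mann \cite{Mann} proved that they lie in $1+q^{2g}$ different components of $\Hom(\pi_1\Sigma,\mathrm{Homeo}_+(S^1))$, and hence they also do so in class $C^1$.
\end{proof}

\end{document}
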